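\documentclass{amsart}
\usepackage{amssymb,enumerate}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\mA}{\mathbb A}
\newcommand{\mC}{\mathbb C}
\newcommand{\mG}{\mathbb G}
\newcommand{\mK}{\mathbb K}
\newcommand{\mP}{\mathbb P}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Oc}{\mathcal O}
\newcommand{\bn}{\mathbf n}
\newcommand{\bP}{\mathbf P}
\newcommand{\sm}{\wedge}
\newcommand{\xra}{\xrightarrow}
\newcommand{\td}[1]{\langle #1\rangle}
\newcommand{\Loc}{\mathrm{Loc}}

\numberwithin{equation}{section}
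\newtheorem{theorem}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rk}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newtheorem{construction}[equation]{Construction}

\begin{document}

\title{Algebraic $K$-theory as a localization of the Picard stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Quillen's algebraic $K$-theory is obtained from the suspension spectrum of the stack of line bundles by imposing the projective bundle formula, and nothing else. Neither descent nor homotopy invariance is assumed, and the result holds for quasi-compact algebraic stacks with arbitrary stabilizers, in any characteristic. We deduce universal properties of the nonconnective $K$-theory of stacks and of equivariant topological $K$-theory, and we construct coherently multiplicative Adams operations on the $K$-theory spectra of stacks. We also prove Snaith's theorem in equivariant motivic homotopy theory: for every linearly reductive group over a field, the equivariant $K$-theory spectrum is a telescopic localization of $\Sigma^\infty_+\Pic$.
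\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Snaith \cite{snaith} discovered that complex $K$-theory can be rebuilt from line bundles: it is what becomes of $\Sigma^\infty_+\mC P^\infty$ when the Bott class is made invertible. Schwede \cite{schwede} has recently extended this to all compact Lie groups. For a nonabelian group, the irreducible representations of higher dimension are not line bundles, and yet a localization accounts for them and for all relations between them. In this paper we show that the reason lies in algebraic $K$-theory itself, before any homotopy theory of spaces or schemes is introduced. Line bundles generate $K$-theory, and the projective bundle formula is the only relation.

Let $\Cc$ be a small full subcategory of the algebraic stacks over some base, closed under forming projective bundles. We write $\Pic(X)$ for the groupoid of line bundles on $X$, and $K(X)$ for Quillen's $K$-theory spectrum of the exact category of vector bundles. Viewing a line bundle as a vector bundle defines a morphism
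\[ \eta\ :\ \Sigma^\infty_+\Pic\ \longrightarrow\ K \]
of presheaves of commutative ring spectra on $\Cc$. A module $E$ over $\Sigma^\infty_+\Pic$ {\em satisfies the projective bundle formula} if for every vector bundle $V$ of rank $n\geq 1$ on an object $X$ of $\Cc$, multiplication by $\Oc,\Oc(-1),\dots,\Oc(1-n)$ is an equivalence $E(X)^n\simeq E(\mP(V))$. Our main result is proved as Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\medskip\noindent
{\bf Theorem A.}
{\em Suppose that the stacks in $\Cc$ are quasi-compact and connected. Then $K$ is initial among commutative $\Sigma^\infty_+\Pic$-algebras that satisfy the projective bundle formula. Moreover, $\eta$ is the reflection of $\Sigma^\infty_+\Pic$ into the $\infty$-category of modules that satisfy the projective bundle formula.}
\medskip

Connectedness only serves to make the rank of a vector bundle constant. No topology appears in Theorem A, and in this form it seems to be new even for schemes. For example, $\Cc$ may consist of the iterated projective bundles over a field $F$. The theorem then recovers the entire spectrum $K(F)$ from the Picard groupoids of these varieties. There is also no hypothesis on stabilizers, so the theorem covers Thomason's equivariant $K$-theory for all linear algebraic groups, including the modular and non-reductive ones. In fact we prove that $\eta$ becomes an equivalence after imposing the projective bundle formula in any kind of geometry that receives a suitable functor from smooth stacks over $\mZ$. This includes derived, analytic and topological geometry, see Definition \ref{def:context}.

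The negative $K$-groups appear as soon as one Mayer--Vietoris square is imposed. The next result combines Theorems \ref{thm:nonconnective} and \ref{thm:topological}.

\medskip\noindent
{\bf Theorem B.}
{\em
\begin{enumerate}[\em (i)]
\item On noetherian stacks with affine diagonal, finite cohomological dimension and the resolution property, nonconnective $K$-theory is initial among commutative $\Sigma^\infty_+\Pic$-algebras that satisfy the projective bundle formula and descent for the standard cover of $\mP^1$. If $\mA^1$-invariance is imposed as well, one obtains homotopy $K$-theory.
\item Let $G$ be a compact Lie group, and let $\bP_G$ be the classifying space for equivariant line bundles. In naive $G$-spectra, $KU_G$ is initial among commutative $\Sigma^\infty_+\bP_G$-algebras that satisfy the projective bundle formula.
\end{enumerate}}
\medskip

When transfers are available, the projective bundle formula can be enforced by inverting homotopy classes. Let $G$ be a linearly reductive group over a field, and let $\SH^G$ be Hoyois' equivariant stable motivic homotopy category. In Construction \ref{con:preBott} we use the flag variety of a representation $W$ to define a representation-graded homotopy class $b_W$ of $\Sigma^\infty_+\Pic$. Following Schwede, we call it a {\em pre-Bott class}. In Theorem \ref{thm:motivic} we prove:

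\medskip\noindent
{\bf Theorem C.}
{\em For every linearly reductive group $G$ over a field, $\eta$ induces an equivalence
\[ (\Sigma^\infty_+\Pic)[\,b_W^{-1}\mid W\ne 0\,]\ \simeq\ \KGL \]
of commutative algebras in $\SH^G$, from the telescopic localization by all pre-Bott classes to the equivariant $K$-theory spectrum.}
\medskip

Theorem A also produces morphisms out of $K$-theory. As an example, we construct in Theorem \ref{thm:adams} the Adams operation $\Psi^k$ on the $K$-theory of stacks, as a morphism of commutative ring spectra into an explicit localization of $K$. This is an algebraic counterpart of the stable global Adams operation announced in \cite{schwede}.

The proof of Theorem A has three steps. In Section \ref{sec:splitting} we show that the projective bundle formula alone implies the Whitney sum formula; the usual proofs of this use open covers. In Section \ref{sec:rank} we show that the rank filtration of Waldhausen's delooping of $K$-theory splits in every theory with the projective bundle formula, and that primitive classes are detected on line bundles. In Section \ref{sec:main} we show that multiplication by the Bott class makes every class primitive, and that inverting it erases the difference between a spectrum and its infinite loop space.

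\medskip
{\bf History and related results.}
Motivic versions of Snaith's theorem, for schemes without group action, are due to Gepner--Snaith \cite{gepner-snaith} and Spitzweck--{\O}stv{\ae}r \cite{spitzweck-oestvaer}. The closest precursor of Theorem A is the theorem of Annala and Iwasa \cite{annala-iwasa} that the nonconnective $K$-theory of schemes is the universal {\em Zariski sheaf} with an action of $\Pic$ and the projective bundle formula. The formulation in terms of the projective bundle formula is theirs, and we recover their result in Remark \ref{rk:AI}. These papers calculate the cohomology of the stack of vector bundles by approximating it with Grassmannians. On stacks this approximation fails, because it only sees the completion of a representation ring.

In topology, Snaith proved an equivariant version for naive spectra and abelian groups; the introduction of \cite{schwede} gives an account. Schwede's theorem treats genuine spectra for all compact Lie groups, by reduction to the classical theorem through geometric fixed points. Theorem C is the algebraic analogue of his telescopic description of $KU_G$. Our classes are different from his, and we make no statement about norms or ultra-commutative structures. Our proofs use neither fixed points nor any earlier form of Snaith's theorem.

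Several ingredients have models in the literature. That stable operations are additive, and hence controlled by line bundles, is the principle behind \cite{gepner-snaith} and Riou's work \cite{riou}. Deforming an extension over $\mP^1$ goes back to Bismut--Gillet--Soul\'e \cite{bgs}, and such $\mP^1$-homotopies are used systematically in \cite{ahi}. The rank filtration is Quillen's \cite{quillen:finite}, and its splitting mirrors Miller's splitting of the unitary group \cite{miller}. Corollary \ref{cor:regular} mirrors the regularity of Euler classes in Hausmann's global group laws \cite{hausmann}.

\medskip
{\bf Conventions.}
Presheaves take values in animae or spectra, their colimits and smash products are formed objectwise, and `commutative' means $E_\infty$. We extend a presheaf of spectra $E$ to arbitrary presheaves of animae by taking limits, and we write $E^*(X)=\pi_{-*}E(X)$; a tilde denotes reduced groups. The projective bundle $\mP(V)$ parametrizes line subbundles of $V$, and $t=\Oc(-1)$ is the tautological one. We base $\mP^1$ at the point $1$.

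\section{Projective bundle localizations}\label{sec:setup}

In this section we fix the generality in which we work, and we record the formal properties of the projective bundle formula.

We write $\Sm$ for the $(2,1)$-category of algebraic stacks that are smooth and of finite presentation over $\mZ$, with non-empty and geometrically connected fibers. It is essentially small and closed under finite products and projective bundles. Its objects are connected.

\begin{construction}[Flags and $K$-theory]
For a tuple $\bn=(n_1,\dots,n_r)$ of non-negative integers, we let $\Fl_\bn$ be the stack of flags $0=V_0\subset V_1\subset\dots\subset V_r$ of vector bundles and subbundles in which $V_i/V_{i-1}$ has rank $n_i$. As the classifying stack of a parabolic subgroup of a general linear group, it belongs to $\Sm$. Special cases are $\Vect_n=\Fl_{(n)}$, the Picard stack $\Pic=\Vect_1$, and the stack $\Fl_{1^n}$ of complete flags.

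On $\Sm$ we have the presheaves of commutative ring spectra $A=\Sigma^\infty_+\Pic$ and $K$, and the morphism $\eta\colon A\to K$. Waldhausen's construction \cite{waldhausen} describes the first delooping of $K$-theory as
\begin{equation}\label{eq:U}
U\ =\ \Omega^\infty\Sigma K\ \simeq\ |S_\bullet|\ ,\qquad S_r\ =\ {\coprod}_{\bn=(n_1,\dots,n_r)}\ \Fl_\bn\ .
\end{equation}
The coproduct is formed in presheaves. The infinite loop structure of $U$ is induced by the direct sum of flags.
\end{construction}

\begin{defn}[Geometric context]\label{def:context}
A {\em geometric context} is a small $\infty$-category $\Cc$ together with a functor $\rho$ from $\Sm$ to presheaves on $\Cc$ such that $\rho$ preserves finite products and pullbacks of projective bundles, and takes projective bundles to representable morphisms.
\end{defn}

A {\em vector bundle} of rank $n$ on a presheaf $X$ is then a morphism $V\colon X\to\rho(\Vect_n)$, and $\mP(V)$ is the pullback of $\rho(\Fl_{(1,n-1)})$. The colimit preserving extension $\rho_!$ of $\rho$ preserves finite products. So it induces a symmetric monoidal left adjoint on presheaves of spectra, whose right adjoint is given by $(\rho^*E)(Y)=E(\rho(Y))$. We again write $\eta\colon A\to K$ for the image of $\eta$ under $\rho_!$. Since $\rho_!$ preserves finite products and colimits, it commutes with the passage from commutative monoids to spectra. Thus $A=\Sigma^\infty_+\rho(\Pic)$, and $K$ is described by \eqref{eq:U} with $\rho(\Fl_\bn)$ in place of $\Fl_\bn$.

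\begin{eg}\label{eg:contexts}
The Yoneda embedding makes $\Sm$ a geometric context, the {\em universal} one. Any small full subcategory of the classical or derived stacks over a fixed stack is a geometric context if it is closed under projective bundles; here $\rho(Y)(X)$ is the anima of all morphisms from $X$ to $Y$. This includes categories of $G$-schemes, viewed as stacks over $BG$. Categories of complex analytic spaces or of $G$-spaces give further examples, by mapping into the stack $Y(\mC)$. In all these cases, for non-empty $X$, the spectrum $K(X)$ is the $K$-theory of the exact category of vector bundles of constant rank on $X$.
\end{eg}

\begin{defn}[Projective bundle formula]
An $A$-module $E$ in presheaves of spectra on a geometric context {\em satisfies the projective bundle formula} if the morphism
\begin{equation}\label{eq:pbf}
(1,t,\dots,t^{n-1})\ :\ E(X)^n\ \longrightarrow\ E(\mP(V))
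\end{equation}
is an equivalence for all $X$ in $\Cc$ and all vector bundles $V$ of rank $n\geq1$ on $X$. We write $\Dc$ for the full subcategory of $\Mod_A$ spanned by these modules.
\end{defn}

\begin{prop}\label{prop:formal}\
\begin{enumerate}[\em (i)]
\item For $E$ in $\Dc$, the morphism \eqref{eq:pbf} is an equivalence for vector bundles on arbitrary presheaves $X$.
\item The subcategory $\Dc$ is closed under limits and colimits. Its inclusion has a left adjoint $\Loc\colon\Mod_A\to\Dc$, and this is a symmetric monoidal localization. The unit $R=\Loc(A)$ is initial among commutative $A$-algebras that satisfy the projective bundle formula.
\end{enumerate}
\end{prop}
\begin{proof}
Part (i) follows by writing $X$ as a colimit of representable presheaves, because colimits of presheaves are stable under pullback. The closure properties in (ii) hold because limits and colimits are objectwise. The objects of $\Dc$ are the local objects for a set of morphisms, namely the shifts of the morphisms $A\sm\mP(V)_+\to(A\sm X_+)^n$ that corepresent \eqref{eq:pbf}. So the left adjoint exists. By (i), the presheaf $E(Y\times-)$ lies in $\Dc$ for every $E$ in $\Dc$ and every presheaf $Y$. Hence local equivalences are stable under tensoring with arbitrary $A$-modules, and the remaining claims follow from \cite[Proposition 2.2.1.9]{lurie}.
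\end{proof}

\section{The splitting principle without descent}\label{sec:splitting}

In this section and the next we work in the universal context $\Sm$. We shall calculate the cohomology of the flag stacks with coefficients in any $E$ in $\Dc$. The main point is the Whitney formula for a sum of two line bundles, Theorem \ref{thm:whitney}.

We write $h(X)=\pi_0R(X)$, and $h_0=h(\Spec\mZ)$. Then $E^*(X)$ is naturally a module over the commutative ring $h(X)$. A line bundle on $X$ acts through a unit of $h(X)$, which we denote by the same symbol. For a vector bundle $V$ of rank $n$ on $X$ there is a unique monic polynomial $\chi_V$ of degree $n$ over $h(X)$ with $\chi_V(t)=0$, so that
\[ h(\mP(V))\ =\ h(X)[t]/(\chi_V(t))\ . \]
These polynomials are compatible with pullback, and $\chi_L(x)=x-L$ for a line bundle $L$. If $V'$ is a subbundle of $V$, then restriction to $\mP(V')$ shows that $\chi_{V'}$ divides $\chi_V$.

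We let $z$ be the universal line bundle on $\Pic$. For $g\in h(\Pic)$ and a line bundle $L$ on $X$, we write $g(L)\in h(X)$ for the pullback of $g$ along the classifying morphism. In particular $g(1)\in h_0$ is the value on the trivial line bundle. The classes $1$ and $t-z$ are a basis of $h(\mP(z\oplus\Oc))$. Restricting to the section $\mP(z)$ shows that there is a unique class $Dg\in h(\Pic)$ with
\begin{equation}\label{eq:divided}
g(t)\ =\ g+(t-z)\cdot Dg\qquad\text{in $h(\mP(z\oplus\Oc))$.}
\end{equation}

\begin{theorem}\label{thm:whitney}
The relation $(t-z)(t-1)=0$ holds in $h(\mP(z\oplus\Oc))$. In particular, $(t-1)^2=0$ in $h(\mP^1)$.
\end{theorem}
\begin{proof}
Both $z$ and $1$ are roots of $\chi_{z\oplus\Oc}$. So there is a class $e\in h(\Pic)$ such that
\[ \chi_{z\oplus\Oc}(x)\ =\ (x-z)(x-1-e)\qquad\text{and}\qquad (z-1)\cdot e\ =\ 0\ . \]
We must show that $e=0$. Restricting \eqref{eq:divided} to the section $\mP(\Oc)$ gives $g(1)=g+(1-z)Dg$, and hence $e\cdot g=e\cdot g(1)$ for all $g\in h(\Pic)$. We pull back the relation $(z-1)e=0$ along $t$, and we use \eqref{eq:divided} and the relation $(t-1)(t-z)=e\cdot(t-z)$. This yields
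\[ 0\ =\ (t-1)\cdot e(t)\ =\ (t-1)\cdot e+(t-z)\cdot e\cdot De\ . \]
The coefficient of $t$ in this equation is $e\cdot(1+De)$. Thus
\begin{equation}\label{eq:1+c}
e\cdot(1+c)\ =\ 0\ ,\qquad\text{where $c=(De)(1)\in h_0$.}
\end{equation}
It now suffices to show that $c$ is nilpotent.

By divisibility we can write
\[ \chi_{\Oc^2}(x)=(x-1)(x-a)\qquad\text{and}\qquad\chi_{\Oc^3}(x)=(x-1)(x-a)(x-a') \]
with $a,a'\in h_0$. These are units because $t$ is a unit. The class $e(t)\in h(\mP^2)$ is annihilated by $t-1$, so it equals $c'(t-a)(t-a')$ for some $c'\in h_0$. Its restriction to $\mP^1$ is then $c'(1-a')(t-a)$. By \eqref{eq:divided}, this restriction is also $e(1)+(t-1)c$. Comparing coefficients of $t$ gives $c=c'(1-a')$. So it suffices to show that $a'$ maps to $1$ under every homomorphism from $h_0$ to a field $F$.

Suppose that $a'\ne1$ in $F$. Raising the coordinates to the $m$-th power is an endomorphism of $\mP^{n-1}$ that pulls back $t$ to $t^m$. So $\chi_{\Oc^n}(x)$ divides $\chi_{\Oc^n}(x^m)$ for all $m\geq1$. Hence the subsets $\{1,a\}$ and $\{1,a,a'\}$ of $F^\times$ are closed under taking powers. This forces $a=\pm1$ and then $a'=-1$; in particular, $F$ does not have characteristic $2$.

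If $a=-1$, then $(x-1)(x+1)^2$ divides $(x^2-1)(x^2+1)^2$, which is false. If $a=1$, we consider the morphism $\mP^1\times\mP^1\to\mP^2$ that multiplies two binary linear forms. It pulls back $t$ to $t_1t_2$. So the element
\[ (t_1t_2-1)^2(t_1t_2+1)\ =\ 4(t_1-1)(t_2-1) \]
vanishes in the ring
\[ F\otimes_{h_0}h(\mP^1\times\mP^1)\ =\ F[t_1,t_2]/((t_1-1)^2,(t_2-1)^2)\ . \]
This is false as well. So $c$ is nilpotent, and \eqref{eq:1+c} shows that $e=0$.
\end{proof}

We write $z_1,\dots,z_n$ for the universal line bundles on $\Pic^n$, and also for the successive quotients of the universal flag on $\Fl_{1^n}$.

\begin{cor}\label{cor:regular}
For $E$ in $\Dc$ and $i\ne j$, multiplication by $z_i-z_j$ is injective on $E^*(\Pic^n)$.
\end{cor}
\begin{proof}
After a change of coordinates on $\Pic^n$, it suffices to show that $z-1$ acts injectively on $E^*(X\times\Pic)$ for all $X$ in $\Sm$. Formula \eqref{eq:divided} also holds for $g\in E^*(X\times\Pic)$, as an equation in $E^*(X\times\mP(z\oplus\Oc))$. By Theorem \ref{thm:whitney}, it implies $(t-1)\cdot g(t)=(t-1)\cdot g$. If $(z-1)g=0$, then the left hand side vanishes, and the projective bundle formula gives $g=0$.
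\end{proof}

\begin{prop}\label{prop:split}
Let $s\colon\Pic^n\to\Fl_{1^n}$ classify the flag with stages $z_1\oplus\dots\oplus z_i$.
\begin{enumerate}[\em (i)]
\item For $E$ in $\Dc$, the map $s^*\colon E^*(\Fl_{1^n})\to E^*(\Pic^n)$ is injective.
\item If a vector bundle $V$ has a complete flag with successive quotients $L_1,\dots,L_n$, then $\chi_V(x)=\prod_i(x-L_i)$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The sections $0,1\colon X\to X\times\mP^1$ induce the same map on $E^*$, because both pull back $t$ to the trivial line bundle. We take $X=\Fl_{1^n}$, with universal flag $V_\bullet$, and we choose a section of $\Oc(1)$ on $\mP^1$ that vanishes at $0$ and generates at $1$. For $1\leq i<n$ we push out the extension
\[ 0\longrightarrow V_i\longrightarrow V_n\longrightarrow V_n/V_i\longrightarrow0 \]
along the resulting morphism $V_i\to V_i\otimes\Oc(1)$. This gives an extension of $V_n/V_i$ by $V_i\otimes\Oc(1)$ on $X\times\mP^1$, which inherits a complete flag. Its restriction to $1$ is the universal flag, and its restriction to $0$ is the induced flag on $V_i\oplus V_n/V_i$. So the endomorphism of $\Fl_{1^n}$ that splits the flag at stage $i$ induces the identity of $E^*(\Fl_{1^n})$. The composite of these $n-1$ endomorphisms factors through $s$.

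(ii) By (i) it suffices to consider the bundle $z_1\oplus\dots\oplus z_n$ on $\Pic^n$. Every $z_i$ is a root of its polynomial, and the differences of these roots are non-zero-divisors by Corollary \ref{cor:regular}.
\end{proof}

For a tuple $\bn$ of positive integers with sum $n$, we let $\Lambda_\bn\subset\mZ[z_1,\dots,z_n]$ be the ring of invariants of the Young subgroup $\Sigma_{n_1}\times\dots\times\Sigma_{n_r}$. We abbreviate $\Lambda_{(n)}$ to $\Lambda$.

\begin{prop}\label{prop:flags}
Let $E$ be in $\Dc$. Pullback along $\Fl_{1^n}\to\Fl_\bn$ is injective on $E^*$. The image of $\Lambda_\bn$ in $h(\Fl_{1^n})$ lies in the subring $h(\Fl_\bn)$, and multiplication is an isomorphism
\[ \Lambda_\bn\otimes_\Lambda E^*(\Vect_n)\ \xra{\ \cong\ }\ E^*(\Fl_\bn)\ . \]
\end{prop}
\begin{proof}
The morphism $\Fl_{1^n}\to\Fl_\bn$ is an iterated projective bundle. So $E^*(\Fl_{1^n})$ is a direct sum of copies of $E^*(\Fl_\bn)$, indexed by the monomials in which the exponent of each $z_j$ is at most the number of later variables in its block. This proves injectivity. By Proposition \ref{prop:split} (ii), the elementary symmetric functions of the $i$-th block are, up to sign, the coefficients of $\chi_{V_i/V_{i-1}}$. So they lie in $h(\Fl_\bn)$.

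The monomials above form a basis of $\mZ[z_1,\dots,z_n]$ over $\Lambda_\bn$. Hence
\[ \mZ[z_1,\dots,z_n]\otimes_{\Lambda_\bn}E^*(\Fl_\bn)\ \cong\ E^*(\Fl_{1^n})\ . \]
We apply this to $\bn$ and to $(n)$. It shows that the multiplication map becomes bijective after the faithfully flat extension from $\Lambda_\bn$ to $\mZ[z_1,\dots,z_n]$.
\end{proof}

\section{Cohomology of the rank filtration}\label{sec:rank}

In this section we study the cohomology of the based presheaf $U=|S_\bullet|$ from \eqref{eq:U}. It behaves like that of the infinite unitary group. The two consequences that we need are stated in Corollary \ref{cor:primitive}.

\begin{construction}[Rank filtration]
We let $U_n$ be the realization of the simplicial subobject of $S_\bullet$ formed by the flags of total rank at most $n$. Then $U_0$ is a point, $U_1=S^1\sm\Pic_+$, and $U$ is the colimit of the $U_n$. The morphism $U_1\to U=\Omega^\infty\Sigma K$ is adjoint to $\Sigma\eta$. Direct sum gives a morphism $U_1^{\times n}\to U_n$ that takes the fat wedge into $U_{n-1}$. So it induces a morphism
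\[ \mu_n\ :\ U_1^{\sm n}=S^n\sm\Pic^n_+\ \longrightarrow\ U_n/U_{n-1}\ . \]
\end{construction}

\begin{theorem}\label{thm:rank}
For $E$ in $\Dc$ and $n\geq1$, the map $\mu_n^*\colon\tilde E^*(U_n/U_{n-1})\to\tilde E^*(U_1^{\sm n})$ is injective.
\end{theorem}
\begin{proof}
The quotient $U_n/U_{n-1}$ is the realization of a based simplicial presheaf. Its non-degenerate $r$-simplices are the stacks $\Fl_\bn$ for the $r$-tuples of positive integers with sum $n$. We index these tuples by their sets of proper partial sums $I\subseteq\{1,\dots,n-1\}$. The two outer faces lower the rank, so they map to the basepoint. The inner faces omit one stage of the flag, that is, one element of $I$. The skeleton filtration is finite. By Proposition \ref{prop:flags}, the first page of its spectral sequence is the complex
\begin{equation}\label{eq:complex}
{\bigoplus}_{\bn}\ \Lambda_\bn\otimes_\Lambda E^*(\Vect_n)\ ,
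\end{equation}
graded by the length of $\bn$, with the alternating sum of the inclusions as differential.

The Schubert polynomials $\mathfrak S_w$ for $w\in\Sigma_n$ form a $\Lambda$-basis of $\mZ[z_1,\dots,z_n]$. Those for which the descent set of $w$ is contained in $I$ form a $\Lambda$-basis of the corresponding ring $\Lambda_\bn$; see \cite{macdonald}. So \eqref{eq:complex} is a direct sum, over $w$, of complexes with one copy of $E^*(\Vect_n)$ for each subset $I$ that contains the descent set of $w$. Such a summand is acyclic unless the descent set is all of $\{1,\dots,n-1\}$. This only happens for the longest permutation, whose Schubert polynomial is the monomial $m=z_1^{n-1}z_2^{n-2}\cdots z_{n-1}$.

So the second page is concentrated in the top filtration. Let
\[ q\ :\ U_n/U_{n-1}\ \longrightarrow\ S^n\sm(\Fl_{1^n})_+ \]
collapse the $(n-1)$-skeleton. Suppressing suspension isomorphisms, we conclude that every class in $\tilde E^*(U_n/U_{n-1})$ has the form $q^*(m\cdot y)$ for some $y\in E^*(\Vect_n)$.

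The non-degenerate $n$-simplices of $(S^1)^{\sm n}$ are the $n!$ simplices of the standard triangulation of a cube. The simplex indexed by $\sigma\in\Sigma_n$ has orientation $\sgn(\sigma)$, and on it $\mu_n$ classifies the flag with stages $z_{\sigma(1)}\oplus\dots\oplus z_{\sigma(i)}$. The restriction $\bar y$ of $y$ to $\Pic^n$ is invariant under permutations. Therefore
\[ \mu_n^*q^*(m\cdot y)\ =\ \pm\sum_{\sigma\in\Sigma_n}\sgn(\sigma)\cdot\sigma(m)\cdot\bar y\ =\ \pm\prod_{i<j}(z_i-z_j)\cdot\bar y\ . \]
If this class vanishes, then $\bar y=0$ by Corollary \ref{cor:regular}. Hence $y=0$ by Propositions \ref{prop:split} (i) and \ref{prop:flags}.
\end{proof}

A class in $\tilde E^*(U)$ is {\em primitive} if its pullback along the addition $U\times U\to U$ is the sum of its pullbacks along the two projections.

\begin{cor}\label{cor:primitive}
Let $E$ be in $\Dc$.
\begin{enumerate}[\em (i)]
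\item The restriction map $\tilde E^*(U)\to\tilde E^*(U_1)$ is surjective.
\item A primitive class in $\tilde E^*(U)$ that vanishes on $U_1$ is zero.
\end{enumerate}
\end{cor}
\begin{proof}
The projection $U_1^{\times n}\to U_1^{\sm n}$ has a stable section. So Theorem \ref{thm:rank} shows that the composite
\begin{equation}\label{eq:inj}
\tilde E^*(U_n/U_{n-1})\ \longrightarrow\ \tilde E^*(U_n)\ \longrightarrow\ \tilde E^*(U_1^{\times n})
\end{equation}
is injective. By the long exact sequence, all restriction maps $\tilde E^*(U_n)\to\tilde E^*(U_{n-1})$ are then surjective. Hence $\tilde E^*(U)$ is the inverse limit of the groups $\tilde E^*(U_n)$, and (i) follows.

A class as in (ii) pulls back to zero on $U_1^{\times n}$ for every $n$. If it vanishes on $U_{n-1}$, then its restriction to $U_n$ comes from $U_n/U_{n-1}$, and so it is zero by the injectivity of \eqref{eq:inj}. By induction it vanishes on every $U_n$, and hence on $U$.
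\end{proof}

\section{$K$-theory as a localization}\label{sec:main}

In this section we prove our main result, Theorem \ref{thm:main}. Corollary \ref{cor:primitive} concerns the presheaf of animae $U$, while we need a statement about $K$ as a spectrum and as an $A$-module. The Bott class bridges both gaps. Until the end of the proof we stay in the universal context.

\begin{construction}[The Bott operator]
For a based presheaf or a presheaf of spectra $Y$, we write
\[ \td Y\ =\ \Loc(A\sm Y) \]
for the free object of $\Dc$ on $Y$. This construction is symmetric monoidal and preserves colimits, and homotopy classes of morphisms from $\td Y$ to $E$ form the group $\tilde E^0(Y)$.

The {\em Bott class} is $\beta=t-1\in\tilde A^0(\mP^1)$. For an $A$-module $M$, multiplication by $\beta$ is a natural $A$-linear morphism $\beta_M\colon\mP^1\sm M\to M$. By the projective bundle formula, $\Loc(\beta_A)\colon\td{\mP^1}\to R$ is an equivalence. Hence so is $\Loc(\beta_M)=\Loc(\beta_A)\otimes\Loc(M)$, for every $M$. In particular we have natural equivalences $\td{\mP^1\sm Y}\simeq\td Y$. The {\em Bott operator} of an $A$-module $M$ is the endomorphism
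\[ \delta\ :\ \td M\ \simeq\ \td{\mP^1\sm M}\ \xra{\td{\beta_M}}\ \td M\ . \]
We emphasize that $\td M$ only depends on the underlying presheaf of spectra of $M$, and that $\delta$ is not an equivalence in general.

The morphism $\beta_M$ also induces a based morphism $\mP^1\sm\Omega^\infty M\to\Omega^\infty M$. So we obtain in the same way an endomorphism $\delta$ of $\td{\Omega^\infty M}$. Both operators are natural in the $A$-module $M$, and they commute with the counit $\td{\Omega^\infty M}\to\td M$. We write $[\delta^{-1}]$ for the sequential colimit along $\delta$. Colimits in $\Dc$ are objectwise, so this colimit inverts $\delta$ on homotopy presheaves.
\end{construction}

\begin{prop}\label{prop:cross}
For $A$-modules $M$ and $M'$, the operator $\delta$ on $\td{\Omega^\infty M\times\Omega^\infty M'}$ induces the zero endomorphism of the quotient $\td{\Omega^\infty M\sm\Omega^\infty M'}$.
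\end{prop}
\begin{proof}
We write $Y=\Omega^\infty M$ and $Y'=\Omega^\infty M'$. The induced endomorphism comes from the composite
\[ \mP^1\sm Y\sm Y'\ \xra{\text{diagonal}}\ (\mP^1\sm Y)\sm(\mP^1\sm Y')\ \longrightarrow\ Y\sm Y'\ . \]
Under the equivalence $\td{\mP^1\sm\mP^1}\simeq R$, the reduced diagonal $\td{\mP^1}\to\td{\mP^1\sm\mP^1}$ is the class $(t-1)^2$ in $\tilde R^0(\mP^1)\subset h(\mP^1)$. It vanishes by Theorem \ref{thm:whitney}.
\end{proof}

\begin{prop}\label{prop:linearize}
For every objectwise connective $A$-module $M$, the counit induces an equivalence $\td{\Omega^\infty M}[\delta^{-1}]\simeq\td M[\delta^{-1}]$.
\end{prop}
\begin{proof}
We set $\Phi(M)=\td{\Omega^\infty M}[\delta^{-1}]$. This functor is reduced. By Proposition \ref{prop:cross}, the cofiber of $\Phi(M)\oplus\Phi(M')\to\Phi(M\oplus M')$ is trivial, so $\Phi$ preserves finite sums. It also preserves geometric realizations of connective modules, because $\Omega^\infty$ does. The suspension $\Sigma M$ is the realization of the simplicial module $S^1_\bullet\sm M$, whose terms are finite sums of copies of $M$. So the assembly morphism $\Sigma\Phi(M)\to\Phi(\Sigma M)$ is an equivalence. The counits identify $M$ with the colimit of the sequence $\Sigma^{-m}\Sigma^\infty\Omega^\infty\Sigma^mM$ along the assembly morphisms. This is compatible with $\delta$, because $\delta$ is natural. Exchanging the two colimits gives
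\[ \Phi(M)\ \simeq\ \colim_m\Sigma^{-m}\Phi(\Sigma^mM)\ \simeq\ \td M[\delta^{-1}]\ .\qedhere \]
\end{proof}

\begin{prop}\label{prop:telescopes}
The morphism $\eta$ induces an equivalence $\td A[\delta^{-1}]\simeq\td K[\delta^{-1}]$.
\end{prop}
\begin{proof}
The suspension of $\td\eta$ is the composite
\[ \td{\Sigma A}\ =\ \td{U_1}\ \xra{\ j\ }\ \td U\ =\ \td{\Omega^\infty\Sigma K}\ \xra{\text{counit}}\ \td{\Sigma K}\ . \]
We claim that $\delta j$ and $j\delta$ are homotopic. Let
\[ f,g\ :\ \mP^1_+\sm U_1=S^1\sm(\mP^1\times\Pic)_+\ \longrightarrow\ U_1\ \longrightarrow\ U \]
be induced by the line bundles $t\otimes z$ and $z$. Since $\eta$ is $A$-linear, the restriction of the Bott morphism $\mP^1\sm U\to U$ to $\mP^1_+\sm U_1$ is the difference $f-g$, formed with the addition of $U$. The source is a suspension, so we may form the difference with the suspension coordinate instead. Hence $\Sigma^\infty(f-g)=\Sigma^\infty f-\Sigma^\infty g$. The right hand side is multiplication by $\beta$ on $\Sigma A=\Sigma^\infty U_1$, followed by the morphism to $\Sigma^\infty U$. Since $\mP^1_+\to\mP^1$ has a stable section, this proves the claim.

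So both morphisms in the composite are $\mZ[\delta]$-linear on homotopy presheaves. By Proposition \ref{prop:linearize}, it suffices to show that $\pi_*(j)$ becomes bijective after inverting $\delta$. Corollary \ref{cor:primitive} (i) for $E=\td{U_1}$ says that $j$ has a retraction. So $\pi_*(j)$ is injective.

Now let $\theta\colon\td U\to E$ be the cofiber of $j$, viewed as a class in $\tilde E^0(U)$. Let $\alpha,p_1,p_2\colon\td{U\times U}\to\td U$ be induced by the addition and the projections. These come from morphisms of $A$-modules, so they commute with $\delta$. The class $\theta(\alpha-p_1-p_2)$ vanishes on $U\vee U$, so it factors through $\td{U\sm U}$. Proposition \ref{prop:cross} then gives
\[ \theta\delta(\alpha-p_1-p_2)\ =\ \theta(\alpha-p_1-p_2)\delta\ =\ 0\ . \]
So the class $\theta\delta$ is primitive. Its restriction to $U_1$ is $\theta\delta j=\theta j\delta=0$. Hence $\theta\delta=0$ by Corollary \ref{cor:primitive} (ii). This means that $\delta$ maps $\pi_*\td U$ into the image of $\pi_*(j)$.
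\end{proof}

\begin{theorem}\label{thm:main}
In every geometric context, $\Loc(\eta)\colon\Loc(A)\to\Loc(K)$ is an equivalence. In other words, for every $A$-module $E$ that satisfies the projective bundle formula, restriction along $\eta$ is an equivalence
\[ \map_A(K,E)\ \xra{\ \simeq\ }\ \map_A(A,E)\ . \]
\end{theorem}
\begin{proof}
We start with the universal context. Let $C$ be the cofiber of $\eta$ in $\Mod_A$. The bar resolution presents $C$ as the realization of the free $A$-modules $A\sm A^{\sm r}\sm C$. So $\Loc(C)$ is the realization of a simplicial object $B_\bullet$ of $\Dc$ with $B_r=\td{A^{\sm r}}\otimes\td C$.

The bar resolution is functorial in the module, and it commutes with smashing with $\mP^1$. So the $A$-linear morphism $\beta_C$ induces a simplicial endomorphism
\[ B_\bullet\ \simeq\ \td{\mP^1}\otimes B_\bullet\ \longrightarrow\ B_\bullet\ , \]
which in degree $r$ is $\td{A^{\sm r}}\otimes\delta$. Proposition \ref{prop:telescopes} says that $\td C[\delta^{-1}]=0$. Hence the sequential colimit along this endomorphism vanishes in every simplicial degree. On the realization, however, the endomorphism is an equivalence, because $\Loc(\beta_C)$ is one. Since colimits commute with each other, we conclude that $\Loc(C)=0$.

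Now let $E$ satisfy the projective bundle formula in an arbitrary context $(\Cc,\rho)$. Since $\rho$ preserves pullbacks of projective bundles, Proposition \ref{prop:formal} (i) shows that $\rho^*E$ satisfies the projective bundle formula on $\Sm$. The claim for $E$ follows from the claim for $\rho^*E$ by adjunction.
\end{proof}

\begin{cor}\label{cor:main}
Let $\Cc$ be a small full subcategory of the algebraic stacks over some base that is closed under projective bundles, and whose objects are quasi-compact and connected. Then $K\simeq\Loc(A)$, and $K$ is initial among commutative $A$-algebras that satisfy the projective bundle formula.
\end{cor}
\begin{proof}
By Theorem \ref{thm:main} and Proposition \ref{prop:formal} (ii), we only need that $K$ satisfies the projective bundle formula. This is \cite[\S8, Theorem 2.1]{quillen} for schemes and \cite[Theorem 3.1]{thomason} for quotient stacks. Quillen's proof applies unchanged to a quasi-compact algebraic stack. It uses that every vector bundle on $\mP(V)$ has a regular twist, and that regular bundles have a canonical finite resolution. That resolution commutes with flat base change, so both facts can be checked on an affine smooth cover.
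\end{proof}

\section{Nonconnective $K$-theory, topological $K$-theory and Adams operations}

In this section we draw the first consequences of Theorem \ref{thm:main}. The common feature of the first two is that the Bott class acquires positive simplicial degree, so that inverting it creates negative homotopy groups.

Let $\Cc$ be a category of stacks as in Example \ref{eg:contexts} that is also closed under products with $\mA^1$ and $\mG_m$. A presheaf {\em satisfies descent for the standard cover of $\mP^1$} if for all $X$ in $\Cc$ it takes the square formed by $X\times\mG_m$, the two charts $X\times\mA^1$, and $X\times\mP^1$ to a pullback.

\begin{prop}\label{prop:bounded}
Let $E$ be an $A$-module that satisfies the projective bundle formula and descent for the standard cover of $\mP^1$. Let $N$ be an $A$-module whose homotopy presheaves vanish in all sufficiently large degrees. Then $\map_A(N,E)=0$.
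\end{prop}
\begin{proof}
The module $N$ is the colimit of its covers $\tau_{\geq-m}N$, and each of these has a finite Postnikov filtration. So we may assume that $N$ is concentrated in a single degree. Let $P$ be the pushout of the presheaves $\mA^1\leftarrow\mG_m\to\mA^1$, based at $1\in\mG_m$. By the two hypotheses on $E$, the composite
\[ P\sm N\ \longrightarrow\ \mP^1\sm N\ \xra{\beta_N}\ N \]
induces an equivalence on $\map_A(-,E)$. The line bundle $t$ is trivial on both charts, so the based morphism $P\to\Pic$ factors through $S^1\sm\mG_m$. Hence the composite factors through an $A$-linear morphism $S^1\sm\mG_m\sm N\to N$, which is zero for degree reasons.
\end{proof}

We write $\mK(X)$ for the nonconnective $K$-theory of perfect complexes on $X$, and $KH(X)=|\mK(X\times\Delta^\bullet)|$, formed with the algebraic simplices.

\begin{theorem}\label{thm:nonconnective}
Suppose that the stacks in $\Cc$ are noetherian and have affine diagonal, finite cohomological dimension and the resolution property. Then $\mK$ is initial among commutative $A$-algebras that satisfy the projective bundle formula and descent for the standard cover of $\mP^1$. Moreover, $KH$ is initial among those that are in addition $\mA^1$-invariant.
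\end{theorem}
\begin{proof}
On such stacks, $\mK$ satisfies Zariski descent and the projective bundle formula, and in positive degrees it agrees with the $K$-theory of vector bundles; see \cite{thomason-trobaugh} for schemes and \cite{krishna-ravi,khan} for stacks. By cofinality, restricting to bundles of constant rank does not change the positive $K$-groups. So Proposition \ref{prop:bounded} applies to the cofiber of $K\to\mK$. Together with Theorem \ref{thm:main}, this shows that $A\to\mK$ is the reflection into the modules with the two properties. This reflection is a symmetric monoidal localization, by the proof of Proposition \ref{prop:formal}, and the first claim follows.

Both properties are preserved by geometric realization, so they hold for $KH$. Since $\mK\to KH$ is the reflection into $\mA^1$-invariant modules, the second claim follows in the same way.
\end{proof}

\begin{rk}[The theorem of Annala and Iwasa]\label{rk:AI}
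Let $\Cc$ be a category of quasi-compact and quasi-separated derived schemes as above that is closed under quasi-compact open subschemes. Let $N$ be the cofiber of $K\to\mK$. Then $\tau_{\geq2}N$ vanishes on affine schemes, so it admits no non-zero morphisms to Zariski sheaves. Proposition \ref{prop:bounded} applies to $\tau_{\leq1}N$. Hence $\mK$ is the universal Zariski sheaf of $A$-modules with the projective bundle formula, which is the universality theorem of \cite{annala-iwasa}.
\end{rk}

Now let $G$ be a compact Lie group. A {\em naive $G$-spectrum} is a presheaf of spectra on the orbit $\infty$-category of $G$. We say that a module over the naive suspension spectrum $\Sigma^\infty_+\bP_G$ satisfies the projective bundle formula if the cohomology theory that it represents does so for complex $G$-vector bundles over finite $G$-CW-complexes.

\begin{theorem}\label{thm:topological}
In naive $G$-spectra, $KU_G$ is initial among commutative $\Sigma^\infty_+\bP_G$-algebras that satisfy the projective bundle formula.
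\end{theorem}
\begin{proof}
Let $\Cc$ be the category of compact $G$-ENRs, with $\rho(Y)(X)$ the groupoid of morphisms of topological stacks $[X/G]\to Y(\mC)$. The functor from $\Cc$ to $G$-homotopy types preserves finite products. So it extends to a symmetric monoidal left adjoint $\lambda$ from presheaves of spectra on $\Cc$ to naive $G$-spectra. The right adjoint sends a naive $G$-spectrum to the theory that it represents. We have
\[ (\lambda M)(G/H)\ \simeq\ |M(G/H\times\Delta^\bullet)|\ , \]
with the topological simplices, because both sides preserve colimits in $M$ and agree on representable presheaves.

Every $H$-vector bundle over a simplex with trivial action is a product bundle. So $\lambda A=\Sigma^\infty_+\bP_G$, and $(\lambda K)(G/H)$ is the $K$-theory of the topological category of complex $H$-representations. Thus $\lambda K$ is the objectwise connective cover of $KU_G$. Hence $KU_G$ is obtained from $\lambda K$ by inverting $\lambda(\beta)$, the non-equivariant Bott class in degree $2$.

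If $E$ satisfies the projective bundle formula, then $\lambda(\beta)$ acts invertibly on $E$. Theorem \ref{thm:main} and adjunction now give
\[ \map_{\lambda A}(KU_G,E)\ \simeq\ \map_{\lambda A}(\lambda K,E)\ \simeq\ \map_{\lambda A}(\lambda A,E)\ . \]
The theory $KU_G$ satisfies the projective bundle formula by \cite[\S3]{segal}. So it is the reflection of $\lambda A$ into the modules with this property, and we conclude as in Proposition \ref{prop:formal} (ii).
\end{proof}

For the rest of this section, $\Cc$ is as in Corollary \ref{cor:main}.

\begin{construction}
Let $k\geq1$. For a vector bundle $V$ of rank $n$ on $X$, we define $s_k(V)\in K_0(X)$ by substituting the exterior powers of $V$ for the elementary symmetric functions in the symmetric polynomial
\[ \prod_{1\leq i<j\leq n}\frac{z_i^k-z_j^k}{z_i-z_j}\ . \]
Inverting all classes $s_k(V)$ in $K(X)$ defines a presheaf of commutative ring spectra $K[s_k^{-1}]$. On a connected quasi-projective variety its value is $K(X)[1/k]$, because there the classes of rank zero are nilpotent.
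\end{construction}

\begin{theorem}[Adams operations]\label{thm:adams}
The anima of morphisms of presheaves of commutative ring spectra
\[ \Psi^k\ :\ K\ \longrightarrow\ K[s_k^{-1}] \]
that extend the $k$-th power endomorphism of $\Pic$ is contractible.
\end{theorem}
\begin{proof}
Let $p\colon\mP(V)\to X$ be a projective bundle, with $V$ of rank $n$. We claim that
\begin{equation}\label{eq:loc}
K[s_k^{-1}](\mP(V))\ \simeq\ K(\mP(V))\otimes_{K(X)}K[s_k^{-1}](X)\ .
\end{equation}
Let $W$ be a vector bundle on $\mP(V)$. For large $m$, the sheaf $W'=p_*(W(m))$ is a vector bundle and $p^*W'\to W(m)$ is surjective. By the defining formula, $s_k(W(m))$ divides $p^*s_k(W')$, and it is a unit multiple of $s_k(W)$. So $s_k(W)$ is already invertible on the right hand side, which proves the claim.

By \eqref{eq:loc}, the classes $1,t,\dots,t^{n-1}$ are a basis of $K[s_k^{-1}](\mP(V))$ over $K[s_k^{-1}](X)$. The matrix that expresses $1,t^k,\dots,t^{k(n-1)}$ in this basis has as determinant the quotient of two Vandermonde determinants, namely $s_k(V)$. So these classes are a basis, too. Thus $K[s_k^{-1}]$ satisfies the projective bundle formula when $A$ acts through the $k$-th power endomorphism of $\Pic$, and Corollary \ref{cor:main} applies.
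\end{proof}

By the splitting principle, $\Psi^k$ induces the classical Adams operation on $K_0$, followed by the localization map.

\section{Equivariant motivic $K$-theory as a telescopic localization}

In this section $G$ is a linearly reductive algebraic group over a field $k$. We construct the pre-Bott classes and show that inverting them enforces the projective bundle formula. Theorem \ref{thm:main} then identifies the result with $K$-theory.

Our geometric context is the category $\Sm^G$ of smooth $G$-quasi-projective $k$-schemes. All schemes, bundles and morphisms in this section are equivariant. An {\em affine bundle} is a torsor under a vector bundle. Hoyois \cite{hoyois:six} defines a presentably symmetric monoidal stable $\infty$-category $\SH^G(X)$ for every $G$-quasi-projective scheme $X$, and we write $\SH^G$ for its value at $\Spec k$. We use the following facts from \cite{hoyois:six} and, for (f), from \cite{hoyois:cdh,thomason}.
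\begin{enumerate}[(a)]
\item As a presentably symmetric monoidal $\infty$-category, $\SH^G$ is obtained from presheaves of spectra on $\Sm^G$ by universally imposing Nisnevich descent, invariance under affine bundles, and invertibility of the spheres $S^W\simeq\mP(W\oplus k)/\mP(W)$ of all representations.
\item Pullback is symmetric monoidal, and it is conservative for affine bundles. For smooth $f$, the functor $f^*$ has a left adjoint $f_\sharp$ that satisfies base change and the projection formula. The Thom spheres $S^V$ of vector bundles are invertible, and multiplicative in short exact sequences.
\item A finite filtration of $X$ by closed subschemes, with strata $j_i\colon X_i\to X$, gives every object $Z$ of $\SH^G(X)$ a natural finite filtration with quotients $j_{i!}j_i^*Z\simeq Z\otimes j_{i!}(1)$.
\item For a smooth projective scheme $p\colon F\to\Spec k$ with tangent bundle $T$, the object $p_\sharp S^{-T}$ is dual to $\Sigma^\infty_+F$. The evaluation is induced by the collapse of $F\times F$ onto the Thom space of the normal bundle of the diagonal.
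\item Every $X$ admits an affine bundle whose total space is an affine scheme.
\item There is a commutative algebra $\KGL$ in $\SH^G$ whose underlying presheaf of commutative ring spectra on $\Sm^G$ is Thomason's equivariant $K$-theory $K^G$. The class of the structure sheaf of the zero section is a Thom class for every vector bundle.
\end{enumerate}
We also write $A$ for the image of $\Sigma^\infty_+\Pic$ in $\SH^G$, and $A_X$ for its pullback to $X$. By (f), the morphism $\eta$ makes $\KGL$ a commutative $A$-algebra. A class $S^V\to A_X$ is {\em invertible} in an $A$-algebra if multiplication by it is an equivalence.

\begin{construction}[The pre-Bott classes]\label{con:preBott}
Let $L$ be a line bundle on $X$. The class $1-t\cdot L^{-1}$ in $A^0(\mP(L\oplus\Oc))$ vanishes on the retract $\mP(L)$. So it comes from a unique class
\[ u_L\ :\ S^L\ \longrightarrow\ A_X\ . \]
The restriction of $u_L$ to the zero section is $1-L^{-1}$. For a vector bundle $V$ with a complete flag, we let $u_V\colon S^V\to A_X$ be the product of these classes over the successive quotients. The class $1-t\cdot L^{-1}$ is that of the Koszul complex of the zero section. So the image of $u_V$ in $\KGL$ is the Thom class of $V$, whatever the flag.

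Now let $W$ be a representation of dimension $n\geq1$, and let $p\colon F\to\Spec k$ be its variety of complete flags. The endomorphisms that preserve the tautological flag form a subbundle $\mathfrak b$ of $p^*\End(W)$, with quotient the tangent bundle $T$. A Borel subgroup of $GL_n$ preserves a complete flag in its Lie algebra, and we fix the induced complete flag in $\mathfrak b$. By (d), the dual of $p$ is a morphism $\pi\colon1\to p_\sharp S^{-T}$. The {\em pre-Bott class} of $W$ is the composite
\[ b_W\ :\ S^{\End(W)\oplus W^{2n}}\ \xra{\ \pi\ }\ p_\sharp S^{\mathfrak b\oplus p^*W^{2n}}\ \xra{u_{\mathfrak b}\cdot u_{p^*W}^{2n}}\ A\ , \]
where $p^*W$ carries the tautological flag.

We let $B$ be the initial commutative $A$-algebra in which all $b_W$ are invertible. As usual for classes defined on invertible objects of a stable $\infty$-category, its underlying module is a telescope. It is the sequential colimit of shifts of $A$ along multiplications by pre-Bott classes, in which each of the countably many isomorphism classes of non-zero representations occurs infinitely often.
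\end{construction}

\begin{prop}\label{prop:invertible}
The pre-Bott classes are invertible in $\KGL$.
\end{prop}
\begin{proof}
Under the Thom isomorphisms, $\pi$ induces a $K_0^G(k)$-linear map $p_!\colon K^G_0(F)\to K^G_0(k)$. The image of $b_W$ is $p_!(1)$ times the Thom class of $\End(W)\oplus W^{2n}$. We identify $p_!$ with the direct image $p_*$ of coherent sheaves by a standard argument, compare \cite{panin}.

By the projective bundle formula, $K^G_0(F\times F)$ is the tensor square of $K_0^G(F)$ over $K_0^G(k)$. The collapse map in (d) is defined by deformation to the normal bundle, so it pulls back the Thom class to $[\Oc_\Delta]$. Since $\pi$ is dual to $p$, we get $(1\otimes p_!)[\Oc_\Delta]=1$. We also have $(p_*\otimes1)((x\otimes1)[\Oc_\Delta])=x$ for all $x\in K_0^G(F)$. Hence
\[ p_!(x)\ =\ (p_*\otimes p_!)((x\otimes1)\cdot[\Oc_\Delta])\ =\ p_*(x)\ . \]
As $F$ is an iterated projective bundle, $p_*(1)=1$.
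\end{proof}

\begin{prop}\label{prop:enforce}
For every vector bundle $V$ of rank $r\geq1$ on a scheme $X$ in $\Sm^G$, the morphism
\[ (1,t,\dots,t^{r-1})\ :\ B_X\sm\mP(V)_+\ \longrightarrow\ B_X^r \]
is an equivalence in $\SH^G(X)$.
\end{prop}
\begin{proof}
We write $C_V$ for the cofiber of this morphism; it commutes with pullback.

We begin with two observations. A vector bundle on an affine $G$-scheme is a subbundle of the pullback of a representation, because its dual is generated by a finite-dimensional invariant space of sections. So by (b) and (e), the vanishing of an object that is functorially attached to vector bundles of rank $r$ need only be checked for the tautological bundle on the Grassmannian of $r$-planes in a representation $W$.

Next, let $Z$ be a $B_X$-module, let $F$ be the flag variety of an $n$-dimensional representation $W$, and write $p$ also for the projection $X\times F\to X$. By base change and the projection formula, multiplication by $b_W$ on $Z$ factors through the image under $p_\sharp$ of multiplication by $u_{\mathfrak b}\cdot u_{p^*W}^{2n}$ on $p^*Z$. Since $b_W$ acts invertibly, we conclude:
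\begin{equation}\label{eq:criterion}
\text{if $u_{p^*W}^{2n}$ acts as zero on $p^*Z$, then $Z=0$.}
\end{equation}

Step 1: the class $u_L$ is invertible in $B$ for every line bundle $L$.
We may assume that $L$ is the tautological bundle on $X=\mP(W)$. Let $Z$ be the cofiber of multiplication by $u_L$ on $B_X$. Then $u_L^2$ acts as zero on $Z$. Let $W_\bullet$ be the tautological flag. We filter $X\times F$ by the closed subschemes on which $L\subset W_i$. On the $i$-th of the $n$ strata, the morphism $L\to W_i/W_{i-1}$ is an isomorphism. So on every stratum $u_L$ is a factor of $u_{p^*W}$, and $u_{p^*W}^2$ acts as zero on the restriction of $p^*Z$. By (c), the module $p^*Z$ has a filtration of length $n$ on whose quotients $u_{p^*W}^2$ acts as zero. Hence $Z=0$ by \eqref{eq:criterion}.

Step 2: $C_V=0$ if $V$ has a complete flag.
The splittings of a short exact sequence of vector bundles form an affine bundle. So by (b) we may assume that $V$ is a sum of line bundles. Tensoring $V$ with a line bundle only multiplies $t$ by a unit. So we may assume that $V=V'\oplus\Oc$ with $V'=L_1\oplus\dots\oplus L_{r-1}$, and by induction on the rank that $C_{V'}=0$.

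The projection $t\to V'$ is a section of $V'\otimes t^{-1}$ on $\mP(V)$ that vanishes exactly on $\mP(\Oc)$. Pulling back $u_{V'\otimes t^{-1}}$ along it gives a class on
\[ \mP(V)/(\mP(V)\setminus\mP(\Oc))\ \simeq\ \mP(V)/\mP(V')\ \simeq\ S^{V'}\ . \]
This class is $u_{V'}$, because on the chart $V'\subset\mP(V)$ the bundle $t$ is trivial and the section is the tautological one. Since the section is homotopic to zero, the image of the class on $\mP(V)$ is $e=\prod_i(1-t\cdot L_i^{-1})$. This is a polynomial of degree $r-1$ in $t$ whose leading coefficient is a unit. So we may replace $t^{r-1}$ by $e$ in the morphism under consideration. We then obtain a morphism of cofiber sequences from
\[ B_X\sm\mP(V')_+\ \longrightarrow\ B_X\sm\mP(V)_+\ \longrightarrow\ B_X\sm S^{V'} \]
to $B_X^{r-1}\to B_X^r\to B_X$. It is an equivalence on the first term by induction, and on the last term by Step 1. So $C_V=0$.

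Step 3: the general case.
We may assume that $V$ is the tautological bundle on the Grassmannian $X$ of $r$-planes in $W$. We stratify $X\times F$ by the dimensions of the intersections $V\cap W_i$. On every stratum these intersections are subbundles, and they provide a complete flag of $V$. So $p^*C_V=0$ by Step 2 and (c), and then $C_V=0$ by \eqref{eq:criterion}.
\end{proof}

By Proposition \ref{prop:invertible}, the morphism $A\to\KGL$ extends uniquely to $B$.

\begin{theorem}\label{thm:motivic}
The morphism $B\to\KGL$ is an equivalence of commutative algebras in $\SH^G$.
\end{theorem}
\begin{proof}
Let $\mathcal M$ be the $\infty$-category of $A$-modules in presheaves of spectra on $\Sm^G$. Let $\Dc'$ be the full subcategory of the modules that satisfy the projective bundle formula, Nisnevich descent and invariance under affine bundles. It is a symmetric monoidal localization of $\mathcal M$.

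We claim that the unit of $\Dc'$ is $K^G$. Indeed, $K^G$ lies in $\Dc'$. The morphism $K\to K^G$ is an equivalence on all $X$ for which $[X/G]$ is connected, and every object of $\Sm^G$ is a finite disjoint union of such schemes. So this morphism is a Nisnevich-local equivalence, and the claim follows from Theorem \ref{thm:main}.

We compare $\Dc'$ with $\Mod_B(\SH^G)$, as presentably symmetric monoidal $\infty$-categories under $\mathcal M$. Each of them is obtained from $\mathcal M$ by universally inverting certain morphisms and objects. So a morphism under $\mathcal M$ out of either of them is unique if it exists, and the same holds for $\Mod_A(\SH^G)$. We construct such morphisms in both directions.

We apply the functor $f_\sharp$ for $f\colon X\to\Spec k$ to the equivalence of Proposition \ref{prop:enforce}. This shows that $\mathcal M\to\Mod_B(\SH^G)$ inverts the morphisms that corepresent \eqref{eq:pbf}. So it induces a symmetric monoidal left adjoint
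\[ \sigma\ :\ \Dc'\ \longrightarrow\ \Mod_B(\SH^G)\ , \]
whose right adjoint $\omega$ takes the underlying presheaf.

In $\Dc'$, the object $\mP(W\oplus k)/\mP(W)$ becomes equivalent to the unit, by the projective bundle formula. So (a) provides a morphism $\tau\colon\Mod_A(\SH^G)\to\Dc'$ under $\mathcal M$, and by uniqueness $\sigma\tau$ is extension of scalars to $B$. After identifying its source with the unit, $\tau(b_W)$ is an element $y$ of $K_0^G(k)$, and $\sigma(y)$ is invertible. The composite
\[ K^G\ \longrightarrow\ \omega(B)\ \longrightarrow\ \omega(\KGL)\ =\ K^G \]
is an $A$-algebra endomorphism of the unit of $\Dc'$, and hence the identity. So $y$ is invertible, and $\tau$ factors through $\Mod_B(\SH^G)$.

By uniqueness, the two morphisms are mutually inverse. Hence $\omega$ is an equivalence, and so is $K^G\to\omega(B)$. By the displayed composite, $\omega(B)\to\omega(\KGL)$ is then an equivalence, and therefore so is $B\to\KGL$.
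\end{proof}

\end{document}
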